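\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\eps{\varepsilon}\def\f{\varphi}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}

\title{Smooth times of a flow in any dimension:\\ regularity, partial regularity and a singular orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\alpha$ be a Diophantine number. Consider a flow of bounded speed, on a manifold of any dimension, whose time-$1$ and time-$\alpha$ maps are $C^\infty$. We prove that it is generated by a $C^\infty$ vector field near any point at which the differentials of the maps of small time in $\Z+\alpha\Z$ are bounded, together with their inverses. It follows that a Lipschitz vector field with these two smooth times is $C^\infty$, and that a bounded $BV$ vector field with bounded divergence and these two smooth times is $C^\infty$ outside a closed set of measure zero. The same holds for simultaneously Diophantine families of times. The exceptional set cannot be dispensed with: for every Diophantine $\alpha$ we build, in dimension $3$, a continuous divergence-free $W^{1,1}$ example which is singular along exactly one closed orbit.
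\end{abstract}

{\footnotesize\noindent\emph{Key words}: flows, commuting diffeomorphisms, Diophantine numbers, regular Lagrangian flows, partial regularity, approximation by conjugation.}

\section{Introduction}

\textbf{Standing assumptions and vocabulary.} Manifolds have no boundary and carry an auxiliary Riemannian metric, and ``smooth'' means $C^\infty$. A \emph{flow} $(f^t)_{t\in\R}$ is a continuous action of $\R$. A \emph{smooth time} is a $t$ for which $f^t$ is a smooth diffeomorphism. The flow has \emph{bounded speed} if $\operatorname{dist}(f^t(y),y)=O(|t|)$ as $t\to0$, locally uniformly in $y$. This is the case if its orbits are integral curves of a locally bounded vector field.

Real numbers $\alpha_1,\dots,\alpha_d$ are \emph{simultaneously Diophantine} if there are $c,\gamma>0$ such that $\max_i\operatorname{dist}(q\alpha_i,\Z)\ge cq^{-\gamma}$ for every integer $q\ge1$. For $d=1$ we just say \emph{Diophantine}. We write
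$$\Gamma=\Z+\alpha_1\Z+\dots+\alpha_d\Z .$$

\subsection{Motivation and results}

A flow all of whose times are smooth is generated by a smooth vector field (Bochner and Montgomery \cite{BM}). In dimension $1$, finitely many times are enough. Eynard-Bontemps \cite{Ey} proved that a $C^1$ vector field on an interval is smooth when its smooth times include $1$ and a simultaneously Diophantine family, and that this arithmetic condition is necessary. She also showed that for flows with a fixed point one need not assume the existence of a vector field. For free actions on the line, the corresponding statement is the linearization theorem of Herman, Yoccoz and Fayad--Khanin \cite{He,Yo,FK}.

These proofs rest on the additive cocycle $\log Df^t$, which is specific to dimension $1$. Our purpose is to find out how much of the phenomenon survives in higher dimension. The main result is a criterion that only involves first derivatives at a single point.

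\begin{main}\label{t:A}
Let $\alpha_1,\dots,\alpha_d$ be simultaneously Diophantine. Let $(f^t)$ be a flow of bounded speed on a manifold $M$ for which every $t\in\Gamma$ is a smooth time. For $x\in M$, the following are equivalent:
\begin{enumerate}
\item[(i)] for some $\delta>0$, the linear maps $Df^t(x)$, $t\in\Gamma\cap[0,\delta]$, and their inverses are bounded;
\item[(ii)] on an invariant open neighbourhood of $x$, the flow is generated by a smooth vector field.
\end{enumerate}
\end{main}

Nothing is assumed about the dynamics of the flow, or about its distance to a model. A first consequence is the theorem of \cite{Ey} in every dimension. A second one concerns vector fields that need not even be continuous. For these, the relevant notion of flow is the \emph{regular Lagrangian flow} of DiPerna--Lions and Ambrosio \cite{DL,Am}, recalled in Section~\ref{ss:B}.

\begin{main}\label{t:B}
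Let $\alpha_1,\dots,\alpha_d$ be simultaneously Diophantine.
\begin{enumerate}
\item[(a)] If $1,\alpha_1,\dots,\alpha_d$ are smooth times of the flow of a complete, locally Lipschitz vector field $\xi$ on a manifold, then $\xi$ is smooth.
\item[(b)] Let $\xi$ be a bounded vector field on $\R^m$, locally of bounded variation and with bounded divergence. Let $X$ be its regular Lagrangian flow. Assume that $X(t,\cdot)$ agrees almost everywhere with a smooth diffeomorphism for $t=1,\alpha_1,\dots,\alpha_d$. Then $X$ agrees almost everywhere with a continuous flow, and $\xi$ has a smooth representative on an invariant open set of full measure.
\end{enumerate}
\end{main}

In particular, if the vector field in (b) is periodic and induces a minimal flow on $\T^m$, it is smooth everywhere. In view of the one-dimensional results, one might expect the exceptional set in (b) to be always empty. It is not.

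\begin{main}\label{t:C}
For every Diophantine $\alpha$, there is a volume-preserving flow $(f^t)$ on $\T\times\R^2$, whose orbits are integral curves of a continuous divergence-free vector field $\xi\in W^{1,1}_{\rm loc}$, such that:
\begin{itemize}
\item $f^1=\id$, and $f^\alpha$ is a smooth diffeomorphism;
\item $\xi$ is smooth outside the closed orbit $O=\T\times\{0\}$, and equals $\partial_\theta$ outside a compact set;
\item $\xi$ is not Lipschitz near any point of $O$.
\end{itemize}
\end{main}

Thus the automatic regularity found in dimension $1$ fails in dimension $3$, and condition (i) cannot be removed from Theorem~\ref{t:A}. Finally, the statement of \cite{Ey} that needs no arithmetic condition also holds in all dimensions.

\begin{main}\label{t:D}
If $1$ and an irrational number $\alpha$ are smooth times of the flow of a complete, locally Lipschitz vector field, then the set of smooth times contains a Cantor set depending only on $\alpha$.
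\end{main}

\begin{remark}
We do not know whether a flow of bounded speed as in Theorem~\ref{t:A} can have a singular orbit on a surface, or when $\Gamma$ has rank at least $3$.
\end{remark}

\subsection{Relation with circle diffeomorphisms and KAM theory}

For a free action on the line, Theorem~\ref{t:A} says that a bi-Lipschitz conjugacy to Diophantine rotations is smooth. This is the second half of the linearization theorem \cite{He,Yo,FK}, of which we obtain a new proof. In higher dimension, KAM theory provides statements of a similar kind, but they start from a number of derivatives that grows with the Diophantine exponent; see for instance \cite{SZ}.

The difficulty in starting from one derivative is the following. If $t\in\Gamma$ is a sum of $n$ generators, bounds on first derivatives only give $|D^2f^t|=O(n)$, while Dirichlet's principle only gives $|t|=O(1/n)$. At the scale of its own displacement, $f^t$ therefore has a bounded nonlinearity, which has no reason to be small. We show that at this scale the nonlinearity averages out to a homogeneous quadratic vector field. Bounded speed forces this field to vanish, and this small gain can be iterated.

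Blowing up at a well-chosen point is in the spirit of the renormalization of linear cocycles by Avila and Krikorian \cite{AvK}. The subsequent use of convexity inequalities follows \cite{He,Yo,Ey}.

In Theorem~\ref{t:C}, the diffeomorphism $f^\alpha$ is topologically, but not smoothly, conjugate to a Diophantine rotation of $\T\times\R^2$. This should be compared with Herman's question on pseudo-rotations of surfaces \cite[Question 3.2]{He2}, which we do not address. What matters here is the regularity of the generator. The origins of the construction are discussed in Section~\ref{ss:over}.

Section~\ref{s:reg} contains the proofs of Theorems~\ref{t:A}, \ref{t:B} and \ref{t:D}. Section~\ref{s:ex}, which does not depend on it, contains the proof of Theorem~\ref{t:C}.

\subsection{Formulae and notations}

We write $D^j\f$ for the $j$-th differential of $\f$, $|\cdot|$ for Euclidean and operator norms, and $\|\cdot\|_0$ for the supremum over the domain under consideration. The open ball of centre $z$ and radius $\rho$ is $B(z,\rho)$. All constants may depend on the dimension.

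By Fa\`a di Bruno's formula, $D^j(\f\circ G)$ is a sum of terms $D^l\f(D^{j_1}G,\dots,D^{j_l}G)$ with $j_1+\dots+j_l=j$. The terms with $l=1$ and $l=j$ each occur once. We use Hadamard's convexity inequalities in their local form: if $\f$ is $C^k$ on $B(z,\rho)$, then
\begin{equation}\label{e:Had}\tag{Had}
\rho^j|D^j\f(z)|\le C_k\bigl(\|\f\|_0+\rho^k\|D^k\f\|_0\bigr),\qquad 0\le j\le k .
\end{equation}
This follows from Taylor's formula and the equivalence of norms on polynomials of degree less than $k$.

\section{Proofs of Theorems \ref{t:A}, \ref{t:B} and \ref{t:D}}\label{s:reg}

After a reduction (Section~\ref{ss:red}), we collect estimates on compositions (Section~\ref{ss:norms}) and on a Euclidean algorithm in $\Gamma$ (Section~\ref{ss:brun}). In Section~\ref{ss:control} we prove Theorem~\ref{t:A}, assuming an initial estimate which is established in Section~\ref{ss:blow}.

\subsection{Reduction}\label{ss:red}

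For $j\ge1$, let $\mathcal R_j$ be the open set of points near which $\xi(y)=\frac d{dt}\big|_{t=0}f^t(y)$ exists and is of class $C^j$. It is invariant under $f^t$ for $t\in\Gamma$, because these maps are smooth and commute with the flow. Since $\Gamma$ is dense in $\R$ and $\mathcal R_j$ is open, $\mathcal R_j$ is invariant under the whole flow. Every point of $\mathcal R_1$ satisfies (i). It is therefore enough to prove the following.

\begin{proposition}\label{p:main}
If $x$ satisfies (i), then for every $j\ge1$ the orbit of $x$ meets $\mathcal R_j$.
\end{proposition}

Indeed, all the sets $\mathcal R_j$ then coincide with the set of points satisfying (i).

Fix such a point $x$ and a chart around it, with values in $\R^m$, and write $x_w=f^w(x)$. After reducing $\delta$, we can find a ball $V$ containing $x_w$ for $0\le w\le\delta$, such that $f^t(\overline V)$ lies in the chart for $|t|\le2\delta$, and such that
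\begin{equation}\label{e:speed}
|f^t(y)-y|\le C_0|t|\qquad\text{for } y\in V,\ |t|\le2\delta .
\end{equation}
For $w,t\in\Gamma$ we have $Df^t(x_w)=Df^{w+t}(x)Df^w(x)^{-1}$. By (i) and continuity in $w$, there is $K\ge1$ with
\begin{equation}\label{e:K}
|Df^t(x_w)^{\pm1}|\le K\qquad\text{for all } t\in\Gamma \text{ and } w\in\R \text{ such that } w,\,w+t\in(0,\delta).
\end{equation}

\subsection{$C^k$-norms of composed maps}\label{ss:norms}

In this section $k\ge2$, the maps $g_i=\id+\f_i$, $1\le i\le n$, are $C^k$ on open subsets of $\R^m$, and $G_i=g_i\circ\dots\circ g_1$, with $G_0=\id$.

\begin{lemma}\label{l:prod}
Assume that the points $z_i=G_i(z_0)$ are defined and that
$$\eps:=\sum_i\max_{1\le j\le k}|D^j\f_i(z_{i-1})|\le E .$$
Then for $1\le j\le k$,
$$|D^j(G_n-\id)(z_0)|\le\sum_i|D^j\f_i(z_{i-1})|+C(k,E)\,\eps^2 .$$
\end{lemma}

\begin{proof}
We have $G_i=G_{i-1}+\f_i\circ G_{i-1}$. Hence $|DG_i-I|\le e^\eps-1$ at $z_0$, which gives the case $j=1$. For $j\ge2$,
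$$D^jG_i-D^jG_{i-1}=D^j\f_i(DG_{i-1},\dots,DG_{i-1})+D\f_i\,D^jG_{i-1}+\cdots$$
Each omitted term is a derivative of $\f_i$ applied to derivatives of $G_{i-1}$ of orders less than $j$, one of these orders being at least $2$. Induction on $j$ and the discrete Gronwall inequality give $|D^jG_i|\le C\eps$. Substituting these bounds in the same identity and summing over $i$ gives the statement.
\end{proof}

The next lemma applies when the total displacement is small compared with the scale of the nonlinearity. It is important that the factor $2$ in the conclusion does not depend on $k$.

\begin{lemma}\label{l:tame}
There is $c_k>0$ with the following property. Assume that the $g_i$ are defined on $B(p,R)$ and that
$$\sum_i\|\f_i\|_0\le\Delta,\qquad \sum_i\|D^kg_i\|_0\le A,\qquad 0<\Delta^{k-1}A\le c_k .$$
Then $|D^kG_n|\le2A$ on $B(p,R-2\rho)$, where $\rho=(\Delta/A)^{1/k}$.
\end{lemma}

\begin{proof}
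Let $\eta=\Delta/\rho=\rho^{k-1}A\le c_k^{1/k}\le1$. The successive images of a point of $B(p,R-2\rho)$ stay in $B(p,R-\rho)$. Conjugate all maps by a homothety so that $\rho$ becomes the unit of length. By \eqref{e:Had}, Lemma~\ref{l:prod} applies with $\eps\le C\eta$. It gives $\rho^{k-1}|D^kG_n|\le\eta+C'\eta^2$, which is at most $2\eta$ if $c_k$ is small.
\end{proof}

When the total displacement is too large for this, we use a bound on the linear parts along one orbit.

\begin{lemma}\label{l:frame}
For $K\ge1$ there is $c=c(k,K)>0$ with the following property. Let $z_i=G_i(z_0)$ and $L_i=DG_i(z_0)$. Assume that $g_i$ is defined on $B(z_{i-1},\rho)$, that $|L_i^{\pm1}|\le K$ for all $i$, and that
$$\sum_i\max_{2\le j\le k}\rho^{j-1}\|D^jg_i\|_0\le1 .$$
Then $|D^kG_n|\le(c\rho)^{1-k}$ on $B(z_0,c\rho)$.
\end{lemma}

\begin{proof}
Let $\sigma=\theta\rho$ with $2K\theta\le1$. On $B(0,2)$ set
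$$\hat g_i(y)=\sigma^{-1}L_i^{-1}\bigl(g_i(z_{i-1}+\sigma L_{i-1}y)-z_i\bigr).$$
These maps are tangent to the identity at $0$, so $\sum_i\|\hat g_i-\id\|_{C^k}\le CK^{k+1}\theta$. Choose $\theta$ so that this is at most $1$. The successive images of $B(0,1)$ then stay in $B(0,2)$, and Lemma~\ref{l:prod} bounds the $k$-th derivative of $\hat g_n\circ\dots\circ\hat g_1$ on $B(0,1)$. Thus $|D^kG_n|\le C_kK\sigma^{1-k}$ on $B(z_0,\sigma)$.
\end{proof}

\subsection{Small generators of $\Gamma$}\label{ss:brun}

A \emph{generating tuple} is a list $S=(u_1\ge\dots\ge u_h\ge0)$ of elements generating $\Gamma$. As $\Gamma$ is not cyclic, $u_2>0$. One step of Brun's algorithm \cite{Sc} replaces $u_1$ by $u_1-au_2$, where $a=\lfloor u_1/u_2\rfloor$, and reorders the list.

Starting from $S_0$, we obtain generating tuples $S_s$ and quotients $a_s$. Let $T_s$ be the largest entry of $S_s$. The second entry of $S_s$ is then $T_{s+1}$, and $a_s\le T_s/T_{s+1}$. The entry created at step $s$ is less than $T_s/2$, so $T_{s+h}\le T_s/2$. In particular $2^s\le(2T_0/T_s)^h$, and
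\begin{equation}\label{e:P}
P_s:=\prod_{i<s}(4a_i)\le(2T_0/T_s)^\mu,\qquad \mu=2h+1 .
\end{equation}
The arithmetic hypothesis is used only through the following lemma.

\begin{lemma}\label{l:dioph}
If $\alpha_1,\dots,\alpha_d$ are simultaneously Diophantine with exponent $\gamma$, there is $c>0$, depending on $S_0$, such that $T_{s+1}\ge cT_s^{\nu}$ for all $s$, where $\nu=\mu(2+\gamma)$.
\end{lemma}

\begin{proof}
Each of $1,\alpha_1,\dots,\alpha_d$ is an integer combination of the entries of $S_s$ with coefficients $O(P_s)$. Hence
$$1=qT_s+O(P_sT_{s+1}),\qquad\alpha_i=p_iT_s+O(P_sT_{s+1}),$$
with integers $q,p_i=O(P_s)$. If $q=0$, then $T_{s+1}\ge c/P_s$. Otherwise we have $q\alpha_i-p_i=O(P_s^2T_{s+1})$ for all $i$, so $T_{s+1}\ge cP_s^{-2-\gamma}$. We conclude by \eqref{e:P}.
\end{proof}

\subsection{Control on the generators (proof of Proposition \ref{p:main})}\label{ss:control}

Take $h=d+3$, which determines $\mu$ and $\nu$. Given $j$, fix an integer
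$$k>\nu(1+3\mu)(j+2).$$
A point $p$ being chosen, we say that $u\in\Gamma$ is \emph{controlled at scale $r$} if
$$|D^kf^{u}|\le r^{1-k}\quad\text{and}\quad|D^kf^{-u}|\le r^{1-k}\quad\text{on }B(p,r).$$
It is then controlled at all smaller scales. Here is the initial estimate, which is proved in Section~\ref{ss:blow}.

\begin{lemma}\label{l:start}
There is a point $p=x_{w_0}$, with $w_0\in(0,\delta)$, having the following property. For every $Z\ge1$ there are generating tuples $S_0$ of length $h$, with $T_0$ arbitrarily small, whose entries are all controlled at scale $ZT_0$.
\end{lemma}

We apply it with a large $Z$, chosen below in terms of $k$, $K$ and $C_0$. We take $T_0$ so small that $B(p,ZT_0)\subset V$ and $w_0\pm T_0\in(0,\delta)$.

At step $s$ of the algorithm, the two new maps to be estimated are
\begin{equation}\label{e:G}
G=(f^{\mp T_{s+1}})^{a_s}\circ f^{\pm T_s}.
\end{equation}
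This is a product of at most $2a_s$ factors, whose displacements add up to at most $2C_0T_s$. All its partial products have times in $[-T_s,T_s]$.

\medskip\noindent\textbf{Step 1: control on slowly shrinking balls.}
\emph{For every $s$, the entries of $S_s$ are controlled at scale $r_s=ZT_0P_s^{-3/k}$.}

Since $k>3\mu$, \eqref{e:P} shows that
\begin{equation}\label{e:ratio}
r_s/T_s\ge Z/2\quad\text{for all }s,\qquad r_s/T_s\to\infty .
\end{equation}
Assume the claim for $s$. Write $a=a_s$ and take $r_s$ as the unit of length. The total displacement in \eqref{e:G} is then at most $\Delta=4C_0/Z$, which we may assume is at most $1/4$. We have to show that $|D^kG|\le r^{1-k}$ on $B(p,r)$ for $r=(4a)^{-3/k}$. We distinguish two cases, according to a threshold $a_*$ which depends only on $k$ and $K$.

Suppose that $a>a_*$. The maps $f^{\mp T_{s+1}}$ move points by at most $1/a$. By \eqref{e:Had} with radius $a^{-1/k}\le1/4$,
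$$|D^if^{\mp T_{s+1}}|\le Ca^{-1+i/k}\quad\text{on }B(p,3/4),\qquad2\le i\le k .$$
On the same ball $|D^if^{\pm T_s}|\le C$. With $\rho=a^{-5/(2k)}$, the sum appearing in Lemma~\ref{l:frame} is at most
$$C\rho+Ca\max_{2\le i\le k}\rho^{i-1}a^{-1+i/k}\le C'a^{-1/(2k)} .$$
This is at most $1$ if $a_*$ is large. The linear parts at $p$ of the partial products are bounded by \eqref{e:K}. Lemma~\ref{l:frame} thus gives the estimate at scale $c\rho$, and $c\rho\ge(4a)^{-3/k}$ if $a_*$ is large. This fixes $a_*$.

Suppose that $a\le a_*$. Apply Lemma~\ref{l:tame} with $A=2a$. If $Z$ is large enough in terms of $a_*$, $k$ and $C_0$, then $\Delta^{k-1}A\le c_k$ and $1-2(\Delta/A)^{1/k}\ge4^{-3/k}$. So on $B(p,4^{-3/k})$ we have $|D^kG|\le4a\le r^{1-k}$. This fixes $Z$ and completes the induction.

\medskip\noindent\textbf{Step 2: control on a fixed ball.}
\emph{There are a ball $W$ centred at $p$ and a constant $C$ such that $|D^kf^{T_s}|\le CT_s^{-3\mu}$ on $W$ for all large $s$.}

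Let $s_1$ be large and $r=r_{s_1}$. For $s\ge s_1$ put $A_s=r^{1-k}P_s/P_{s_1}$. Since $r^{1-k}\le CP_{s_1}^3$, we have $A_s\le CP_s^3\le C'T_s^{-3\mu}$, with constants independent of $s_1$.

We show by induction that $|D^kf^{\pm u}|\le A_s$ on a ball $B(p,R_s)$ for every entry $u$ of $S_s$. Step 1 gives this for $s=s_1$, with $R_{s_1}=r$. Apply Lemma~\ref{l:tame} to \eqref{e:G}, with $\Delta=2C_0T_s$ and $A=2a_sA_s$. By Lemma~\ref{l:dioph}, $a_s\le CT_s^{1-\nu}$. Therefore
$$\Delta^{k-1}A\le CT_s^{\,k-\nu-3\mu}\le c_k$$
if $s_1$ is large. We get the bound $2A=A_{s+1}$ on the ball of radius
$$R_{s+1}=R_s-2r\,(C_0T_s/r)^{1/k}.$$
As $T_s$ decays geometrically, the total loss of radius is at most $Cr(T_{s_1}/r_{s_1})^{1/k}$. By \eqref{e:ratio} this is less than $r/2$ for $s_1$ large, and we take $W=B(p,r/2)$.

\medskip\noindent\textbf{Step 3: the vector field.}
Apply \eqref{e:Had} with radius $T_s^{(1+3\mu)/k}$. On a smaller ball around $p$, and for $s$ large, we get
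$$\|f^{T_s}-\id\|_{C^{j+2}}\le CT_s^{1-\theta},\qquad\theta=(j+2)(1+3\mu)/k<1/\nu .$$
Let $s_2$ be large. Every $t\in[0,T_{s_2})$ has a greedy expansion $t=\sum_{s>s_2}b_sT_s$, with integers $0\le b_s\le T_{s-1}/T_s$. By Lemma~\ref{l:dioph},
$$\sum_{s>s_2}b_s\|f^{T_s}-\id\|_{C^{j+2}}\le C\sum_{s>s_2}T_{s-1}T_s^{-\theta}\le C'\sum_{s>s_2}T_{s-1}^{1-\nu\theta}<\infty .$$
By Lemma~\ref{l:prod}, the maps corresponding to the partial sums of the expansion are bounded in $C^{j+2}$ on a fixed ball around $p$, uniformly in $t$. They converge uniformly to $f^t$. By Ascoli's theorem, the maps $f^t$, $0\le t<T_{s_2}$, are $C^{j+1}$ on this ball and depend continuously on $t$ in the $C^{j+1}$ topology.

We finish with a classical averaging argument (cf.\ \cite{BM,Ey}). For small $t_0>0$, the map $\psi=\int_0^{t_0}f^t\,dt$ is a $C^{j+1}$ diffeomorphism near $p$. It satisfies $\psi(f^u(y))=\int_u^{t_0+u}f^t(y)\,dt$ for small $u$. Hence $u\mapsto f^u(y)$ is differentiable at $0$, with derivative
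$$\xi(y)=D\psi(y)^{-1}\bigl(f^{t_0}(y)-y\bigr).$$
This is $C^j$ in $y$, so $p\in\mathcal R_j$.\qed

\subsection{Blow-up along one orbit (proof of Lemma \ref{l:start})}\label{ss:blow}

Choose $0<e'<e<\delta$ in $\Gamma$ with $e'/e$ irrational, and let $R$ be the rotation $w\mapsto w+e' \bmod e$ of $[0,e)$. For $w\in(0,e)\setminus\Gamma$ and $i\ge0$, set
$$t_i(w)=R^i(w)-w\in\Gamma,\qquad L_i(w)=Df^{t_i(w)}(x_w).$$
Then $t_{i+1}-t_i\in\{e',e'-e\}$, and $|L_i^{\pm1}|\le K$ by \eqref{e:K}.

\medskip\noindent\textbf{The averaged quadratic field.}
Let $\mathcal Q$ be the space of homogeneous quadratic maps from $\R^m$ to itself. Define a bounded function $N\colon(0,e)\to\mathcal Q$ and an operator $U$ on $L^2((0,e),\mathcal Q)$ by
$$N(w)(y)=\tfrac12L_1(w)^{-1}D^2f^{t_1(w)}(x_w)(y,y),\qquad (U\phi)(w)=L_1(w)^{-1}\circ\phi(R(w))\circ L_1(w).$$
We have $(U^i\phi)(w)=L_i(w)^{-1}\circ\phi(R^i(w))\circ L_i(w)$, so the powers of $U$ are bounded. By the mean ergodic theorem for power-bounded operators on a Hilbert space \cite{Lo}, the averages $\frac1n\sum_{i<n}U^iN$ converge in $L^2$.

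From now on, $n$ runs through the denominators of the convergents of $e'/e$. After a diagonal extraction, the averages of length $\lfloor\sigma n\rfloor$ converge almost everywhere to this same limit, for every rational $\sigma\in(0,1]$. Let $w_0\notin\Gamma$ be a point where they all converge. Let $Q\in\mathcal Q$ be the limit at $w_0$, and let $N_i=(U^iN)(w_0)$. Since the $N_i$ are bounded,
\begin{equation}\label{e:av}
\max_{l\le n}\Bigl|\frac1n\sum_{i<l}(N_i-Q)\Bigr|\longrightarrow0 .
\end{equation}

Let $p=x_{w_0}$, and omit $w_0$ from the notation. For $0\le i\le n$, consider the rescaled maps
$$G_i(y)=nL_i^{-1}\bigl(f^{t_i}(p+y/n)-f^{t_i}(p)\bigr).$$
We have $G_{i+1}=g_i\circ G_i$, where $g_i$ is a rescaling of one of the two smooth maps $f^{e'}$ and $f^{e'-e}$. Taylor's formula gives
\begin{equation}\label{e:step}
g_i=\id+\tfrac1nN_i+O(n^{-2})
\end{equation}
in $C^{k+1}$ on every bounded set, uniformly in $i$. As long as the points $G_i(y)$ remain in a fixed ball, they move by $O(1/n)$ at each step. Summation by parts and \eqref{e:av} then give
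\begin{equation}\label{e:euler}
G_l(y)=y+\frac1n\sum_{i<l}Q(G_i(y))+o(1),
\end{equation}
with an error which is uniform in $l\le n$ and $y$. Let $\phi^\sigma$ be the local flow of the vector field $Q$. By Gronwall's inequality, $G_n(y)\to\phi^1(y)$ whenever $\phi^1(y)$ is defined.

\medskip\noindent\textbf{The field $Q$ vanishes.}
The distance from $ne'$ to $e\Z$ is at most $e/n$, and $w_0$ is interior to $[0,e)$. Hence $|t_n|\le e/n$ for large $n$, and \eqref{e:speed} gives
$$|L_nG_n(y)-y|\le2C_0e .$$
Extract again so that $L_n$ converges to an invertible map $L$. Then $|L\phi^1(y)-y|\le2C_0e$ whenever $\phi^1(y)$ is defined. Since $Q$ is quadratic, $\phi^1(\sigma y)=\sigma\phi^\sigma(y)$. Therefore
$$|L\phi^\sigma(y)-y|\le2C_0e/\sigma$$
for every $\sigma>0$ for which $\phi^\sigma(y)$ is defined. So the trajectory of $y$ does not blow up, and it converges to $L^{-1}y$ as $\sigma\to+\infty$. The limit of a trajectory is a zero of the vector field. Thus $Q(L^{-1}y)=0$ for every $y$, that is, $Q=0$.

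By \eqref{e:euler}, $G_i\to\id$ uniformly on bounded sets and uniformly in $i\le n$. By \eqref{e:step} and Lemma~\ref{l:prod}, the $G_i$ are bounded in $C^{k+1}$ on bounded sets, so the convergence holds in $C^k$. In the original coordinates this says that, for every $\Lambda>0$ and uniformly in $i\le n$,
\begin{equation}\label{e:small}
|Df^{t_i}|=O(1),\qquad|D^lf^{t_i}|=o(n^{l-1})\quad(2\le l\le k)\qquad\text{on }B(p,\Lambda/n).
\end{equation}

\noindent\textbf{The generating tuple.}
Call $u$ \emph{short} if $|u|\le2e/n$ and $u\in\beta+ie'+e\Z$ for some $0\le i\le n$ and some $\beta\in\{0,1,\alpha_1,\dots,\alpha_d\}$. The convergent with denominator $n$ and the preceding one provide two short elements that generate $e\Z+e'\Z$. Every real number is within $2e/n$ of some $ie'+e\Z$ with $0\le i<n$. So each of $1,\alpha_1,\dots,\alpha_d$ is congruent to a short element modulo $e\Z+e'\Z$. The absolute values of these $d+3$ elements form a generating tuple $S_0$ with $T_0\le2e/n$.

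If $u$ is short, then $f^u=f^{u-t_i}\circ f^{t_i}$, where $u-t_i$ belongs to a finite subset of $\Gamma\cap[-2\delta,2\delta]$ that does not depend on $n$. By Fa\`a di Bruno's formula, \eqref{e:small} also holds for $f^u$. Together with \eqref{e:speed} and \eqref{e:K}, this shows that the maps $y\mapsto n(f^u(p+y/n)-p)$ approach a compact set of invertible affine maps, in $C^k$ on bounded sets. The same is then true of their inverses. Hence $|D^kf^{\pm u}|=o(n^{k-1})$ on $B(p,2eZ/n)$. For large $n$, the entries of $S_0$ are thus controlled at scale $2eZ/n\ge ZT_0$.\qed

\subsection{Proof of Theorem \ref{t:B}}\label{ss:B}

The flow of a locally Lipschitz vector field has bounded speed, and it satisfies (i) at every point by Gronwall's inequality. This proves (a).

For (b) we use two known results. The first is due to Ambrosio \cite{Am}, after DiPerna and Lions \cite{DL} in the Sobolev case. For $\xi$ as in (b), there is a map $X\colon\R\times\R^m\to\R^m$, unique up to null sets, with the following properties. For almost every $y$, $X(\cdot,y)$ is an integral curve of $\xi$ starting at $y$. The image of Lebesgue measure under $X(t,\cdot)$ has density between $e^{-C|t|}$ and $e^{C|t|}$. This is the regular Lagrangian flow, and for all $s,t$ it satisfies $X(s+t,\cdot)=X(s,X(t,\cdot))$ almost everywhere.

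\begin{theorem}[Bianchini--De Nitti \cite{BDN}; Le Bris--Lions \cite{LL} for $W^{1,1}$]\label{t:BDN}
There is a matrix-valued function $W(t,y)$, of bounded variation in $t\in[0,1]$ for almost every $y$, such that for each $t\in[0,1]$,
$$\frac{X(t,y+rz)-X(t,y)}{r}\xrightarrow[r\to0]{}W(t,y)z$$
locally in measure with respect to $(y,z)$.
\end{theorem}

This local statement follows from the one for $BV$ fields by multiplying $\xi$ by a cutoff function, since $\xi$ is bounded.

By the group property, for every $t\in\Gamma$ the map $X(t,\cdot)$ agrees almost everywhere with a smooth diffeomorphism $f^t$. These diffeomorphisms form an action of $\Gamma$, and $\|f^t-f^s\|_0\le\|\xi\|_{L^\infty}|t-s|$. The action therefore extends to a flow of bounded speed, and $f^t(y)=X(t,y)$ for almost every $y$ and all $t$.

Since $\Gamma$ is countable, Theorem~\ref{t:BDN} shows that for almost every $y$ we have $Df^t(y)=W(t,y)$ for all $t\in\Gamma\cap[0,1]$. These matrices are thus bounded. So are their inverses, because $|\det Df^t|\ge e^{-C}$. Hence almost every point satisfies (i), and Theorem~\ref{t:A} gives a smooth generator on an invariant open set of full measure. It agrees with $\xi$ at almost every time along almost every orbit, hence almost everywhere.\qed

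\subsection{Proof of Theorem \ref{t:D}}

We may assume that $0<\alpha<1$. Run the algorithm of Section~\ref{ss:brun} from $S_0=(1,\alpha)$, and fix a ball in a chart. On this ball $\|Df^t-I\|_0\le C|t|$ for small $t\in\Z+\alpha\Z$.

In the proof of Lemma~\ref{l:tame}, we may apply \eqref{e:Had} to $D\f_i$ instead of $\f_i$, with $\eta\ge\sum_i\|D\f_i\|_0$ and $\rho=(\eta/A)^{1/(k-1)}$. As soon as $\eta$ is small in terms of $k$, this gives $|D^kG_n|\le2A$, with a loss of radius $\Delta+\rho$. For the product \eqref{e:G} we can take $\Delta,\eta=O(T_s)$ and $A\ge1$, so the losses are summable. Starting from a large $s$, we obtain $|D^kf^{\pm T_s}|\le CP_s\le C'T_s^{-\mu}$ on a smaller concentric ball.

Given $j$, take $k\ge2j(1+\mu)$. Then \eqref{e:Had} gives $\|f^{\pm T_s}-\id\|_{C^j}\le CT_s^{1/2}$ near the centre, which is summable. By Lemma~\ref{l:prod} and Ascoli's theorem, $f^{\pm t}$ is $C^{j-1}$ there for every $t=\sum_sb_sT_s$ with $b_s\in\{0,1\}$. The ball and $j$ were arbitrary, so all these $t$ are smooth times. They form a compact set without isolated points, which contains a Cantor set.\qed

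\section{Proof of Theorem \ref{t:C}}\label{s:ex}

\subsection{Overview}\label{ss:over}

The flow will be a limit of conjugates of the flow of $\partial_\theta$. This is the method of Anosov and Katok \cite{AK}, in a fibred form where the rotation of the base is fixed (compare \cite{KXZ}). Since $\alpha$ is Diophantine, a resonance only gives a polynomial gain, which cannot pay for all derivatives.

The missing smallness is supplied by the previous conjugacy, which runs the flow of a saddle for a time oscillating between $-b$ and $b$. At one extreme it makes a horizontal shear look exponentially small, and at the other it does the same to a vertical shear. By applying each shear at the right moment, we produce their commutator at a negligible cost. This commutator is a smaller copy of the saddle, and the process can start again.

Placing a perturbation where the existing conjugacy hides it is the idea of Sergeraert's example \cite{Se}, as presented in \cite{Ey}. The use of finite-time hyperbolicity to amplify small perturbations is also familiar for linear cocycles \cite{WY}.

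\subsection{Common basis}\label{ss:basis}

Let $h_r(y)=ry$ and $\square_r=[-r,r]^2$. The time-$t$ map of a vector field $Z$ is denoted by $Z^t$. Fix an odd smooth function $\f$ on $\R$ such that $\f(s)=s$ for $|s|\le\frac12$, $\f>0$ on $(0,1)$, and $\f=0$ outside $(-1,1)$. On $\R^2$ set
$$Z_1=\f(y_2)\partial_1,\qquad Z_2=\f(y_1)\partial_2,\qquad Y=[Z_2,Z_1]=\f(y_1)\f'(y_2)\partial_1-\f'(y_1)\f(y_2)\partial_2 .$$
The flow $g^t=Y^t$ preserves area and is supported in $\square_1$. On $\square_{1/2}$, $Y$ is the linear saddle $y_1\partial_1-y_2\partial_2$. Exchanging the two coordinates exchanges $Z_1$ and $Z_2$ and reverses $Y$. Indices of the $Z_i$, and later of the $X_i$, are read modulo $2$.

Let $k\ge2$ and $N=120k^2$. The free $N$-step nilpotent Lie group on two generators is generated by the two corresponding one-parameter subgroups. So there are real numbers $c_1,\dots,c_l$ such that, as noncommutative power series,
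$$e^{c_1Z_1}e^{c_2Z_2}\cdots e^{c_lZ_l}=e^{[Z_2,Z_1]}\quad\text{modulo terms of degree}>N .$$
In particular the $c_i$ with odd index add up to zero, and so do those with even index. For small $\eps$ and $|\Delta|\le1$, let $s_i=\eps$ for odd $i$ and $s_i=\eps\Delta$ for even $i$. Define $E_{\eps,\Delta}$ by
\begin{equation}\label{e:word}
g^{\eps^2\Delta}=E_{\eps,\Delta}\circ Z_l^{c_ls_l}\circ\dots\circ Z_1^{c_1s_1}.
\end{equation}
The formal identity says that the Taylor expansion of $E_{\eps,\Delta}-\id$ in $\eps$ vanishes up to order $N$. Hence $E_{\eps,\Delta}-\id$ is $\eps^{N+1}$ times a smooth function of $(\eps,\Delta,y)$. The map $E_{\eps,\Delta}$ preserves area and fixes $0$. It is supported in $\square_2$, because a point outside $\square_2$ is moved by at most one of the two shears, for a total time of zero.

Finally, fix disjoint closed intervals $I_1<\dots<I_{l+1}$ in $(0,1)$. Fix smooth functions $\zeta_i\colon[0,1]\to[0,1]$ equal to $0$ on the left of $I_i$ and to $1$ on its right. Fix a smooth function $\beta_k\colon\T\to[-1,1]$ with
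$$\beta_k=(-1)^i\text{ on }I_i\quad(i\le l),\qquad\beta_k=0\text{ on }I_{l+1}.$$

\subsection{Two shears hidden by the saddle}

In this section and the next, $k$ is fixed and $b$ is large. Constants and $o(b)$ terms depend only on $k$ and $\alpha$. We put
$$\rho=e^{-b/k},\qquad\kappa=e^{-b}\rho,\qquad\|X\|_*=\|X\|_0+\int_{\R^2}|DX| .$$

\begin{lemma}\label{l:shears}
There are smooth divergence-free vector fields $X_1,X_2$, supported in $\square_1$, such that:
\begin{enumerate}
\item[(1)] $X_i=(h_\kappa)_*Z_i$ on $\square_{1/2}$, and $\supp X_1\cap\supp X_2\subset\square_\kappa$;
\item[(2)] $\|g^{-b}_*X_1\|_{C^k}+\|g^b_*X_2\|_{C^k}\le Ce^{-b}$;
\item[(3)] $\|g^t_*X_i\|_*\le\rho\,e^{o(b)}$ for $|t|\le b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi$ be the primitive of $\f$ supported in $[-1,1]$. Let $\chi$ be a smooth function supported in $[-1,1]$ and equal to $1$ near $0$. Put
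$$\sigma(y)=e^{-2b}\rho^2\chi(y_1/\rho)\Phi(y_2/\rho),\qquad W=(\partial_2\sigma)\partial_1-(\partial_1\sigma)\partial_2,\qquad X_1=g^b_*W .$$
Let $X_2$ be the image of $X_1$ under the exchange of coordinates. By symmetry it is enough to estimate $X_1$. We have $\|W\|_{C^k}\le Ce^{-2b}\rho^{1-k}$, which gives (2).

Let $\psi^t$ be the flow of $\f$ on $\R$, and let $J_t=1/D\psi^{-t}$, so that
$$\log J_t=\int_0^t\f'\circ\psi^{-s}\,ds .$$
For any $\epsilon>0$, we have $-\epsilon\le\f'\le1$ outside a compact subset of $\{\f\ne0\}$, in which trajectories spend a bounded time. Hence, for $0\le t\le2b$,
$$e^{-o(b)}\le J_t\le e^{2b+o(b)} .$$
In particular $D\psi^{-t}\le e^{o(b)}$. Differentiating the integral twice shows that $D\log J_t$, $D^2\psi^{-t}$ and $D^2\log J_t$ are also bounded by $e^{o(b)}$.

On the strip $|y_2|\le\frac12$ we have $Y=\f(y_1)\partial_1-\f'(y_1)y_2\partial_2$. The lower bound on $J_t$ shows that trajectories starting in $\square_\rho$ satisfy $|y_2|\le\rho e^{o(b)}<\frac12$ up to time $2b$. So for $0\le t\le2b$, the Hamiltonian of $g^t_*W$ is
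$$\sigma_t(y)=e^{-2b}\rho^2\,\chi\bigl(\psi^{-t}(y_1)/\rho\bigr)\,\Phi\bigl(J_t(y_1)y_2/\rho\bigr).$$
For $|y_1|\le\frac12$ this gives $\sigma_b=\kappa^2\Phi(y_2/\kappa)$. Since $\supp X_1\subset\{|y_2|<\frac12\}$, (1) follows.

The function $\sigma_t$ is supported in $\{|y_1|\le1,\ |y_2|\le\rho/J_t(y_1)\}$. On this set, each of the first two differentiations costs a factor of at most $e^{o(b)}J_t/\rho$. Therefore
$$|D\sigma_t|\le e^{-2b+o(b)}\rho J_t,\qquad\int_\R|D^2\sigma_t|\,dy_2\le e^{-2b+o(b)}\rho J_t .$$
The upper bound on $J_t$ now gives (3).
\end{proof}

\subsection{Conjugating diffeomorphisms and their properties}

Write $x=(\theta,\tau)\in\T^2$ and $\partial_\omega=\alpha\partial_\theta+\partial_\tau$. For a smooth family $(F(x))_{x\in\T^2}$ of diffeomorphisms of $\R^2$, let $\|F\|_j$ be the supremum of the derivatives of orders $1$ to $j$ of the two maps $(x,y)\mapsto F(x)^{\pm1}(y)$.

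A \emph{stage of order $k$, height $b$ and radius $r\le1$} is a smooth family of area-preserving diffeomorphisms $H(x)$, supported in $\square_1$ and fixing $0$, given in the form
$$H(x)=F(x)\circ g^{\,b\beta_k(v(x))}\circ h_r^{-1},\qquad v(x)=q\theta-p\tau\in\T,$$
where $p$ and $q\ge1$ are integers and, with $\eta=\partial_\omega v=q\alpha-p$,
$$|p|,\ q,\ |\eta|^{-1},\ \|F\|_{k+2}\ \le\ e^{\sqrt b}.$$
To a stage we attach two families of vector fields on $\R^2$:
$$A_H=(\partial_\omega H)\circ H^{-1},\qquad V_H=(\partial_\theta H)\circ H^{-1}.$$
The first will govern the time-$\alpha$ map, and the second the generator of the flow.

\begin{proposition}\label{p:step}
For each $k\ge2$ there is $b^*_k$ with the following property. Let $H$ be a stage of order $k$, height $b\ge b^*_k$ and radius $r$. Let $\tilde k=k$; if $\|F\|_{k+3}\le e^b$, we also allow $\tilde k=k+1$. Then there is a stage $\tilde H$ of order $\tilde k$, height $\tilde b=e^{b/(10k)}\ge2b$ and radius $\tilde r=\kappa r$, with $|\tilde\eta|\le\tilde b^{-2}$, such that:
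\begin{enumerate}
\item[(a)] $\|A_{\tilde H}-A_H\|_{C^k(\T^2\times\R^2)}\le1/b$;
\item[(b)] for every $x$, $\|V_{\tilde H}-V_H\|_*+\int_{\R^2}|\partial_\theta(V_{\tilde H}-V_H)|\le1/b$;
\item[(c)] $\tilde H(x)=H(x)$ outside $\square_r$ and at the point $(3\tilde r,3\tilde r)$, and $\tilde H(x)(\square_{\tilde r})\subset B(0,1/b)$;
\item[(d)] $\log\|\tilde F\|_j\le C_k(b+\log\|F\|_j)$ for $j\le k+3$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{The new frequency.} By Dirichlet's principle, choose $\tilde v=\tilde q\theta-\tilde p\tau$ with $1\le\tilde q\le\tilde b^2$ and $|\tilde\eta|\le\tilde b^{-2}$, where $\tilde\eta=\tilde q\alpha-\tilde p$. Since $\alpha$ is Diophantine, $|\tilde p|$, $\tilde q$ and $|\tilde\eta|^{-1}$ are bounded by a power of $\tilde b$, hence by $e^{\sqrt{\tilde b}}$. Write $\beta=\beta_k$ and $\tilde\beta=\beta_{\tilde k}$, and set
$$\lambda=\tilde\eta/\eta,\qquad\eps=\tilde b^{-1/4},\qquad\Delta(u)=\eps^{-2}\,\tilde b\,\bigl(\tilde\beta(u+\lambda)-\tilde\beta(u)\bigr).$$
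As $|\lambda|\le\tilde b^{-2}e^{\sqrt b}$, the function $\Delta$ and its derivatives up to order $k+3$ are bounded by $1$.

Represent $v(x)$ in $[0,1)$, and let $u(x)=\tilde v(x)-\lambda v(x)\in\T$. Away from $\{v=0\}$, we have $\partial_\omega u=0$, and the differentials of $u$ and $v$ are constant and $O(\tilde b^2)$.

\medskip\noindent\textbf{The new conjugacy.} A subscript $\kappa$ denotes conjugation by $h_\kappa$; for instance $g_\kappa^t=h_\kappa\circ g^t\circ h_\kappa^{-1}$. With $s_i$ as in Section~\ref{ss:basis} and $\Delta=\Delta(u)$, define
\begin{align*}
P(v,u)&=\bigl(E_{\zeta_{l+1}(v)\eps,\,\Delta}\bigr)_\kappa\circ X_l^{\zeta_l(v)c_ls_l}\circ\dots\circ X_1^{\zeta_1(v)c_1s_1},\\
\Psi(x)&=P(v,u)\circ g_\kappa^{\,\tilde b\tilde\beta(u)},\\
\tilde H(x)&=F(x)\circ g^{\,b\beta(v)}\circ\Psi(x)\circ h_r^{-1}.
\end{align*}
We first describe $P$, using Lemma~\ref{l:shears}(1) and the smallness of $\eps$. On $\square_{4\kappa}$, $P$ is given by the same formula with $X_i$ replaced by $(h_\kappa)_*Z_i$, and it moves points by $O(\eps\kappa)$. A point outside $\square_{2\kappa}$ never enters $\square_\kappa$ while the factors of $P$ are applied. It is therefore moved by at most one of the two fields $X_1$, $X_2$.

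By \eqref{e:word}, it follows that $P=g_\kappa^{\eps^2\Delta(u)}$ on the whole plane for $v$ near $1$, whereas $P=\id$ for $v$ near $0$. So $\Psi=g_\kappa^{\tilde b\tilde\beta(u+\lambda)}$ near $v=1$ and $\Psi=g_\kappa^{\tilde b\tilde\beta(u)}$ near $v=0$. When the representative of $v$ passes from $1$ to $0$, the function $u$ is replaced by $u+\lambda$. Hence $\Psi$ is smooth on $\T^2$.

The map $\Psi(x)$ preserves area, is supported in $\square_1$, and fixes $0$ and $(3\kappa,3\kappa)$. It sends $\square_{2\kappa}$ into $\square_{3\kappa}$. On $\square_{3\kappa}$ the maps $g^t$, $|t|\le b$, are linear, with images in $\square_{3\rho}$. Since $F(x)$ fixes $0$ and is $e^{\sqrt b}$-Lipschitz, this proves (c).

We can write $\tilde H=\tilde F\circ g^{\tilde b\tilde\beta(\tilde v)}\circ h_{\tilde r}^{-1}$, where
$$\tilde F=F\circ g^{\,b\beta(v)}\circ P(v,u)\circ g_\kappa^{\,\tilde b(\tilde\beta(u)-\tilde\beta(\tilde v))}\circ h_\kappa .$$
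The exponent $\tilde b(\tilde\beta(u)-\tilde\beta(\tilde v))$ is $O(\tilde b|\lambda|)$, hence bounded. The flows of the $X_i$ are conjugate by $g^{\pm b}$ to those of $W$ and of its mirror image, which are bounded in $C^1$. So each factor of $\tilde F$ other than $F$, as well as its inverse, has derivatives $e^{O(b)}$ up to order $k+3$. This proves (d). It also gives $\|\tilde F\|_{\tilde k+2}\le e^{O(b)}\le e^{\sqrt{\tilde b}}$, so $\tilde H$ is a stage.

\medskip\noindent\textbf{Proof of (a).} Since $\partial_\omega u=0$,
$$A_{\tilde H}-A_H=\bigl(F\circ g^{\,b\beta(v)}\bigr)_*\bigl(\eta\,\partial_vP\circ P^{-1}\bigr).$$
This vanishes unless $v$ belongs to one of the intervals $I_i$. For $v\in I_i$ with $i\le l$, it equals
$$\eta\,\zeta_i'(v)\,c_is_i\;F_*\bigl(g^{(-1)^ib}_*X_i\bigr).$$
By Lemma~\ref{l:shears}(2), its $C^k$-norm is at most $e^{o(b)}\tilde b^{2k}e^{-b}=e^{-4b/5+o(b)}$. For $v\in I_{l+1}$ we have $\beta(v)=0$, and only the factor $E$ depends on $v$. The $C^k$-norm is then at most
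$$e^{o(b)}\,\tilde b^{2k}\,\kappa^{1-k}\,\eps^{N}\le e^{o(b)+b/5+2kb-3kb}.$$
Both bounds are less than $1/b$ for large $b$.

\medskip\noindent\textbf{Proof of (b).} Let $\Xi=\partial_\theta\Psi\circ\Psi^{-1}$, so that
$$\Xi=\partial_\theta P\circ P^{-1}+\tilde b\,\partial_\theta(\tilde\beta(u))\;P_*(h_\kappa)_*Y .$$
By the description of $P$ given above,
$$\Xi=a_1(x)X_1+a_2(x)X_2+(h_\kappa)_*Z(x,\cdot),$$
where $Z(x,\cdot)$ is supported in $\square_3$. Here $a_i$ is the $\theta$-derivative of the total time for which $X_i$ acts in $P$. The functions $a_1,a_2,Z$ and their first derivatives are $O(\tilde b^5)=O(\rho^{-1/2})$.

Since $g^t$ is linear on $\square_{3\kappa}$ for $|t|\le b$, we have
$$\|g^t_*(h_\kappa)_*Z\|_0\le\rho\|Z\|_0,\qquad\int|D(g^t_*(h_\kappa)_*Z)|\le Ce^{2b}\kappa^2\|DZ\|_0=C\rho^2\|DZ\|_0 .$$
Let $\Xi_1=g_*^{\,b\beta(v)}\Xi$. These bounds and Lemma~\ref{l:shears}(3) give
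$$\|\Xi_1\|_*+\|g_*^{\,b\beta(v)}\partial_\theta\Xi\|_0\le\rho^{1/2}e^{o(b)}.$$
Moreover $\partial_\theta\Xi_1=g_*^{\,b\beta(v)}\partial_\theta\Xi+b\,\partial_\theta(\beta(v))\,[\Xi_1,Y]$, and all these fields are supported in $\square_1$. Hence $\int|\partial_\theta\Xi_1|\le\rho^{1/2}e^{o(b)}$ as well. Finally $V_{\tilde H}-V_H=F_*\Xi_1$, and pushing forward by $F$ multiplies these bounds by at most $e^{O(\sqrt b)}$. As $\rho^{1/2}=e^{-b/(2k)}$, this proves (b).
\end{proof}

\subsection{Convergence of the time-$\alpha$ maps and irregularity of the limit}

Start with the stage $H_0(x)=g^{\,b_0\beta_2(\theta)}$, of order $2$ and radius $1$, with $b_0$ large. Apply Proposition~\ref{p:step} repeatedly to obtain stages $H_n$, of heights $b_n$ and radii $r_n$. Raise the order from $k$ to $k+1$ as soon as $b_n\ge b^*_{k+1}$ and $\|F_n\|_{k+3}\le e^{b_n}$. This happens after finitely many steps at order $k$, because $b_{n+1}=e^{b_n/(10k)}$, whereas $\log\|F_n\|_{k+3}$ obeys the linear recursion (d). So the orders tend to infinity. Also $\sum1/b_n<\infty$.

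The divergence-free vector field $\xi_n=\partial_\theta+V_{H_n}(\theta,0)(y)$ on $\T\times\R^2$ has flow
$$f_n^t(\theta,y)=\bigl(\theta+t,\ H_n(\theta+t,0)\circ H_n(\theta,0)^{-1}(y)\bigr).$$
In particular $f_n^1=\id$. Since $H_n(\theta+\alpha,0)=H_n(\theta+\alpha,1)$, the second component of $f_n^\alpha$ is obtained by integrating the field $A_{H_n}(\theta+\alpha\tau,\tau)$ from $\tau=0$ to $\tau=1$. By (a), the maps $f_n^{\pm\alpha}$ therefore converge in the $C^\infty$ topology.

By (b), $\xi_n$ converges uniformly and in $W^{1,1}_{\rm loc}$ to a continuous divergence-free field $\xi$. The maps $f_n^t$ converge uniformly for $t\in\Z+\alpha\Z$, and the speeds are uniformly bounded. So they converge for all $t$. The limit is a volume-preserving flow $(f^t)$ whose orbits are integral curves of $\xi$, with $f^1=\id$ and $f^\alpha$ a smooth diffeomorphism.

By (c), for $m\ge n\ge1$ we have $H_m=H_n$ outside $\square_{r_n}$. Hence $\xi=\xi_n$ on $\{|y|>1/b_{n-1}\}$, and $\xi$ is smooth outside $O$. It equals $\partial_\theta$ on $O$ and outside $\T\times\square_1$.

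It remains to show that $\xi$ is singular along $O$. Let $z_n=(3r_{n+1},3r_{n+1})$. By (c), $H_m(x)(z_n)=H_n(x)(z_n)$ for all $m\ge n$. So $\theta\mapsto(\theta,y_n(\theta))$ is an orbit of $(f^t)$, where
$$y_n(\theta)=H_n(\theta,0)(z_n)=F_n(\theta,0)\bigl(3\kappa_ne^{b_n\beta(q_n\theta)},\ 3\kappa_ne^{-b_n\beta(q_n\theta)}\bigr)$$
and $\beta$ is the function attached to the stage $H_n$. Thus
$$|y_n(\theta)|=\kappa_n\,e^{\,b_n|\beta(q_n\theta)|+O(\sqrt{b_n})}.$$
These orbits converge uniformly to $O$. On every interval of length $1/q_n$, the function $|\beta(q_n\theta)|$ takes both values $0$ and $1$, so the distance to $O$ varies by a factor $e^{b_n-O(\sqrt{b_n})}$. Finally $q_n\to\infty$, because $q_n\alpha-p_n\to0$. If $\xi$ were Lipschitz near some point of $O$, Gronwall's inequality would bound this factor. This contradiction completes the proof.\qed

\end{document}
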